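\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{defin}[equation]{Definition}
\newtheorem{ex}[equation]{Example}
\def\CC{\mathbb C}\def\PP{\mathbb P}\def\QQ{\mathbb Q}\def\ZZ{\mathbb Z}
\def\TT{\mathbb T}\def\GG{\mathbb G}
\def\cM{\mathcal M}\def\cN{\mathcal N}\def\cO{\mathcal O}
\def\cE{\mathcal E}\def\cF{\mathcal F}\def\cG{\mathcal G}\def\cL{\mathcal L}
\def\fB{\mathfrak B}\def\fn{\mathfrak n}
\def\Proj{\operatorname{Proj}}\def\Pic{\operatorname{Pic}}
\def\ord{\operatorname{ord}}\def\lct{\operatorname{lct}}
\def\ch{\operatorname{ch}}\def\tr{\operatorname{tr}}
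\def\Sym{\operatorname{Sym}}\def\Ram{\operatorname{Ram}}
\def\Aut{\operatorname{Aut}}\def\dv{\operatorname{div}}
\def\SU{\operatorname{SU}}\def\SL{\operatorname{SL}}

\title{K-stability of phylogenetic varieties\\ and limits of moduli of rank two bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every singular stable curve has a phylogenetic model, a torus quotient which
generalizes the toric model of a trivalent graph. We prove that it is a
K-polystable Fano variety whenever the curve has no separating node. It is then
the limit, in the K-moduli space, of the moduli spaces of rank two bundles on
nearby smooth curves. We also find the limit at a general point of each remaining
boundary divisor of $\overline M_g$. In rank two this answers a question of Xu and
Zhuang outside a set of codimension at least two, consisting of curves with separating nodes.
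\end{abstract}

{\footnotesize
\noindent\textit{2020 Mathematics Subject Classification.}
Primary: 14J45; Secondary: 14H60, 14M25, 32Q20.\\
\noindent\textit{Keywords:} conformal blocks, K-moduli, Prym variety, trivalent graph.}

\tableofcontents

\section{Introduction and background}

The starting point of this article is the toric variety $X(\cG)$ which
Buczy\'nska \cite{Bu} attached to a trivalent graph $\cG$. She showed that graphs
with the same topological invariants give deformation equivalent varieties. For
graphs without leaves, Manon \cite{Ma} explained this: the varieties are
degenerations of the moduli space $\SU_C(2,\Lambda)$ of semistable rank two
bundles with determinant $\Lambda$ on a smooth curve $C$. A Fano variety has many
degenerations, but a family of K-semistable Fano varieties has exactly one
K-polystable limit. We ask what this limit is when $C$ acquires nodes.

The plan is as follows. In the rest of this section we discuss earlier work and
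collect our tools. In Section~\ref{s_model} we attach to a singular stable curve
$C$ and a parity $d\in\{0,1\}$ a Fano variety $X_d(C)$. If $C$ is the union of
lines with trivalent dual graph $\cG$, then $X_0(C)=X(\cG)$.
Section~\ref{s_prym} contains the main estimate, which concerns one component of
$C$ at a time. In Section~\ref{s_stability} we combine the components.

\begin{introthm}\label{A}
Let $C$ be a singular stable curve of genus $g\ge2$.
\begin{enumerate}
\item If $C$ has no separating node, then $X_0(C)$ and $X_1(C)$ are K-polystable.
\item If a node separates $C$ into curves of genera $g_1$ and $g_2$, then $X_0(C)$
is K-unstable. So is $X_1(C)$, provided $g_1\neq g_2$.
\end{enumerate}
\end{introthm}

No generality assumption is made on $C$. In Section~\ref{s_families} we apply the
theorem to the flat family of varieties $Y(C,\Lambda)$, defined by conformal
blocks, which extends $\SU_C(2,\Lambda)$ to stable curves.

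\begin{introthm}\label{B}\leavevmode
\begin{enumerate}
\item If $C$ is singular without separating nodes, then $Y(C,\Lambda)$ is
K-semistable. Its K-polystable degeneration is $X_d(C)$, where
$d\equiv\deg\Lambda \pmod 2$.
\item For odd degree, the map $C\mapsto \SU_C(2,\Lambda)$ from $M_g$ to the
K-moduli space extends to a morphism on the locus of all stable curves without
separating nodes. When smooth curves $C_t$ tend to a singular curve $C$ of this
locus, the K\"ahler--Einstein manifolds $\SU_{C_t}(2,\Lambda_t)$ converge to
$X_1(C)$ in the Gromov--Hausdorff sense.
\item Let $C=C_1\cup C_2$ be a general curve with one node and components of
genera $1\le g_1\le g_2$, and let $x_i\in C_i$ be general points. Then
$Y(C,\cO(x_1))$ and $Y(C,\cO(x_1+x_2))$ are K-semistable.
\end{enumerate}
\end{introthm}

So at a general separating node the limit is obtained by making the determinant
odd on the side of smaller genus. We do not determine the limits at special curves
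with separating nodes, and we do not study the fibers of the morphism in part 2.

\subsection{Motivation --- limits of moduli of bundles}

K-polystable Fano varieties of given dimension and volume have a projective moduli
space \cite{Xu}, but its points are rarely known explicitly in high dimension.
Xu and Zhuang \cite[Problem 9]{XZ} pose two questions on moduli spaces of bundles
with fixed determinant. The first is whether they are K-stable for every smooth
curve. The second asks for a modular interpretation of their limits in the
K-moduli space. Theorem~\ref{B} concerns the second question.

\subsection{The models and their stability in the literature}

The link between phylogenetic algebras and the Verlinde formula goes back to
Jeffrey and Weitsman \cite{JW} and to Sturmfels and Xu \cite{SX}. The algebras
which define $X_d(C)$ are Manon's \cite{Ma}. The varieties $Y(C,\Lambda)$ were
constructed by Belkale and Gibney \cite{BG} and by Moon and Yoo \cite{MY}. Toric
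models of both parities are studied in \cite{BGM}.

For $g=2$ and odd degree the moduli space is an intersection of two quadrics, and
its limits were found by Spotti and Sun \cite{SS}. Keller \cite{Ke} proved, by a
degeneration argument, that the odd degree moduli space is K-stable for a general
curve. Cheltsov and Ross \cite{CR} recently proved this for every smooth curve.
Since K-semistability is an open condition and not a closed one, these results do
not decide the stability of the special fibers. For the toric models,
Theorem~\ref{A} is just the barycenter criterion. The difficulty lies in the
components which carry moduli.

Section~\ref{s_prym} owes its strategy to \cite{CR}. Three ideas come from there: a
parity argument with the Lefschetz formula, differential operators built from
commutators with heat operators, and Hecke lines with both ends on a Prym variety.
We carry them out for ramified covers, for all parabolic weights at once, and with
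only those symmetries that the dual graph provides. The final estimate is obtained
from a Newton--Okounkov body. The passage from one component to the whole curve
adapts Zhuang's product theorem \cite{Z1}, and bases compatible with two filtrations
are used as in \cite{AZ}.

\subsection{K-stability}

We work over $\CC$, and Fano varieties are klt. Positive rational multiples of
divisorial valuations are also called divisorial. For a valuation $v$ and a finite
dimensional space $V$ of sections of a line bundle, let $v(V)$ be the maximum of
$\sum v(s_i)$ over all bases $(s_i)$ of $V$. It is attained by any basis compatible
with the filtration by $v$. Recall that two filtrations always have a common
compatible basis.

Let $A_X$ be the log discrepancy on a Fano variety $X$. For sufficiently
divisible $m$ put
\[
S_m(v)=\frac{v\bigl(H^0(-mK_X)\bigr)}{m\,h^0(-mK_X)},\qquad
S_X(v)=\lim_m S_m(v),\qquad \beta_X(v)=A_X(v)-S_X(v).
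\]
We use the following facts; a general reference is \cite{Xu}.
\begin{enumerate}
\item[(K1)] $X$ is K-semistable if and only if $\beta_X(v)\ge0$ for all divisorial
$v$. If a torus acts on $X$, invariant valuations suffice \cite{Z2}.
\item[(K2)] Let a reductive, possibly disconnected, group act on $X$. If
$\beta_X(v)>0$ for the valuation $v$ of every nontrivial equivariant special test
configuration, then $X$ is K-polystable (\cite[Cor.~4.11]{Z2}, see also
\cite[\S1.1]{CR}). The residue field of such a \emph{special} valuation lies in the
function field of the central fiber, which is Fano. So it is the function field of
a rationally connected variety \cite{Zh}.
\item[(K3)] If $X$ is K-polystable, then $\Aut X$ is reductive \cite{ABHX}, and each
divisorial $v$ with $\beta_X(v)=0$ comes from a one-parameter subgroup \cite{BX}.
\item[(K4)] Given $\varepsilon>0$, for large $m$ the inequality
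$S_m(v)\le(1+\varepsilon)S_X(v)$ holds for all divisorial $v$ \cite[Cor.~3.6]{BJ}.
\item[(K5)] K-semistability is open in $\QQ$-Gorenstein families \cite{BLX}. A
K-semistable Fano variety has a unique K-polystable degeneration, which is its
image in the K-moduli space.
\end{enumerate}

\subsection{Parabolic bundles and conformal blocks}\label{s_parabolic}

Let $B$ be a smooth projective curve of genus $\gamma$ with a set $\Sigma$ of
$n\ge1$ marked points, where $2\gamma-2+n>0$. Let $\fB$ be the orbifold curve with
stabilizers of order two at $\Sigma$. The stack $\cM$ of quasi-parabolic
$\SL_2$-bundles is the stack of rank two bundles $E$ on $\fB$ with determinant
$\cO(\frac12\Sigma)$. At $p\in\Sigma$ the fiber splits into eigenlines,
$E_p=E_p^+\oplus E_p^-$.

We have $\Pic\cM=\ZZ\oplus\ZZ^\Sigma$ \cite{LS}. We write its elements as
$\lambda=(k,a)$ and call $k$ the \textbf{level}. The basis of $\ZZ^\Sigma$ is given
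by eigenlines, and the anticanonical class is
\[
\kappa=(4;2,\dots,2).
\]
The space $V(\lambda)=H^0(\cM,\lambda)$ is the space of conformal blocks. It vanishes
unless $0\le a_p\le k$ for all $p$ and $\sum a_p$ is even. From now on we consider
only $\lambda$ with even sum. The ring $R_B=\bigoplus V(\lambda)$ is a normal domain,
as $\cM$ is smooth and connected, and it is finitely generated \cite{MY}.

Stability means slope stability on $\fB$. The semistable locus is the complement of
the common zeros of the spaces $V(m\kappa)$, $m>0$, and its moduli space is
$N^{ss}=\Proj\bigoplus V(m\kappa)$, see \cite{Te}. The stable locus $N^s$ is nonempty
and smooth, of dimension $3\gamma-3+n$. A small general perturbation of the parabolic
weights gives a smooth projective moduli space $N\supset N^s$ with a morphism to
$N^{ss}$. Every $\lambda$ descends to $N$, and $\kappa$ descends to $-K_N$. For
divisible $m$ the system $V(m\kappa)$ has no base points on $N$.

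\begin{lem}\label{localize}
For $x\in N^s$ there are $m_0>0$ and $\sigma\in V(m_0\kappa)$ such that
$U=\{\sigma\ne0\}$ is an affine neighborhood of $x$ in $N^s$ and
$R_B[1/\sigma]=\bigoplus_\lambda H^0(U,\lambda)$.
\end{lem}
\begin{proof}
Take $\sigma$ vanishing on $N^{ss}\setminus N^s$ but not at $x$. A section over $U$ is
a rational section on $\cM$ with poles only along $\sigma=0$. A power of $\sigma$
clears them, because $\cM$ is of finite type outside codimension two.
\end{proof}

The cotangent space of $N^s$ at $E$ is the space of Higgs fields
$\varphi\in H^0(\fB,\operatorname{ad}E\otimes K_\fB)$. A deformation
$\zeta\in H^1(B,T_B(-\Sigma))$ defines on it the quadratic form
$q_\zeta(\varphi)=\langle\zeta,\tr\varphi^2\rangle$. We need two facts about
conformal blocks in families.

\begin{enumerate}
\item[(C1)] Over the base of a versal deformation of $(B,\Sigma)$, the spaces
$V(\lambda)$ form a vector bundle with a projective connection \cite{TUY}. Lift it
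locally to a connection. By the Sugawara construction, $\nabla_\zeta$ is given on
the stable locus by a differential operator of order two. Its principal symbol is
$q_\zeta/(k+2)$, up to a nonzero constant independent of $\lambda$
\cite{La,BZF,BMW}. In genus zero this is the Knizhnik--Zamolodchikov operator.

\item[(C2)] For a stable curve $C$ and $\Lambda=\cO(x_1+\dots+x_j)$, with $x_i$
distinct smooth points, let $Y(C,\Lambda)$ be the $\Proj$ of the algebra of conformal
blocks of levels $4m$ with weight $4m$ at each $x_i$. These varieties form a flat
projective family, and $Y(C,\Lambda)=\SU_C(2,\Lambda)$ for smooth $C$ \cite{BG,MY}.
In that case the algebra is the anticanonical ring \cite{DN}. For nodal curves too,
conformal blocks are sections on the stack of bundles \cite{BF}. Given a set of
nodes, the algebra degenerates flatly to the part of the algebra of the partial
normalization where the two weights at each of these nodes agree \cite{Ma}.
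\end{enumerate}

\section{Phylogenetic models of stable curves}\label{s_model}

\subsection{The model as a torus quotient}

Let $C$ be a singular stable curve of genus $g$ with dual graph $\cG$. A vertex $u$
gives a smooth pointed curve $(B_u,\Sigma_u)$, where $\Sigma_u$ is the set of
half-edges at $u$. We use the notation of Section~\ref{s_parabolic} with subscript
$u$, and put $N=\prod_uN_u$.

\begin{defin}
Fix a set of edges, called \textbf{reversed}, whose cardinality is $d$ modulo two.
A \textbf{labeling of level $k$} is an integer function $a$ on the half-edges with
even sum at each vertex, such that the two values on an edge add up to $k$ if the
edge is reversed and agree otherwise. The \textbf{phylogenetic model} of $C$ is
$X_d(C)=\Proj R(C)$, where
\[
R(C)=\bigoplus_{m\ge0}R_m,\qquad
R_m=\bigoplus_{a\text{ of level }4m}R_{m,a},\qquad
R_{m,a}=\bigotimes_uV_u(4m,a|_u).
\]
\end{defin}

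The ring $R(C)$ is the invariant ring of a diagonalizable group acting on
$\bigotimes R_{B_u}$, so it is normal and finitely generated. The grading by $a$
gives an action of a torus $\TT$ on the model. We write $\kappa$ also for the degree
$(m,a)=(1;2,\dots,2)$. By Lemma~\ref{localize}, every degree occurs in $R(C)$ after
adding a suitable multiple of $\kappa$. Hence $\kappa$ is interior to the cone of
degrees, and $\dim\TT$ is the number of edges.

Tensoring with $\alpha\in\Pic(\fB)[2]$ is an automorphism of $\cM$. Let
$\Ram(\alpha)\subset\Sigma$ be the set of points whose stabilizer acts nontrivially
on $\alpha$. The possible sets $\Ram(\alpha)$ are the subsets of even cardinality.
The automorphism preserves $\kappa$ and exchanges the two eigenlines at the points
of $\Ram(\alpha)$. So it acts on $\Pic\cM$ by
\begin{equation}\label{flip}
a_p\longmapsto k-a_p\quad\text{for }p\in\Ram(\alpha),
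\end{equation}
fixing the other coordinates. It follows that the model depends only on the parity
of the number of reversed edges. In the same way, a marked point of weight $k$ can
be traded for the reversal of an adjacent edge. Thus by (C2) the variety
$Y(C,\Lambda)$ degenerates to $X_d(C)$ for $d\equiv\deg\Lambda$.

\begin{ex}
For a line with three marked points, $V(k,a)$ is one-dimensional if $a$ satisfies
the triangle inequalities and $\sum a_p\le2k$, and is zero otherwise. If all
components of $C$ are such lines and $d=0$, then $R(C)$ is the fourth Veronese
subring of Buczy\'nska's algebra $\CC[\tau(\cG)]$.
\end{ex}

\subsection{Canonical class and valuations}

Write $X=X_d(C)$. Then $\CC(X)=\CC(N)(t_1,\dots,t_{\dim\TT})$, where the $t_i$ are
eigenfunctions whose characters form a basis. Let $v$ be a $\TT$-invariant divisorial
valuation on $X$. Its restriction $w$ to $\CC(N)$ is divisorial or trivial. An
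element $s\in R_{m,a}$ is also a section of a line bundle on $N$, and
\[
v(s)=w(s)+\ell(m,a)
\]
for a linear function $\ell$. Since multiples of $\kappa$ are base point free on $N$,
we have $\ell(\kappa)\ge0$. For the same reason each divisorial $w$ has an extension
with $\ell=0$. We put
\[
S(w)=\lim_m\frac{\sum_a w(R_{m,a})}{m\dim R_m},\qquad
\beta(w)=A_N(w)-S(w),\qquad
\bar\kappa=\lim_m\frac{\sum_a\dim R_{m,a}\cdot(m,a)}{m\dim R_m}.
\]
A valuation on a factor of $N$ is identified with its pullback to $N$.

\begin{prop}\label{fano}
The model $X$ is a Fano variety with anticanonical ring $R(C)$. Moreover
\[
A_X(v)=A_N(w)+\ell(\kappa),\qquad \beta_X(v)=\beta(w)+\ell(\kappa-\bar\kappa).
\]
\end{prop}
\begin{proof}
Let $s_0$ be a homogeneous fraction of degree $\kappa$. By Demazure's description of
normal graded rings, $R_m=H^0(X,\lfloor mD\rfloor)$, where $D$ is the ample
$\QQ$-divisor of $s_0$. Put $r=3g-3$. Then
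\[
\dim R_m=\frac{D^r}{r!}m^r-
\frac{(\frac12K_X+\{mD\})\cdot D^{r-1}}{(r-1)!}m^{r-1}+O(m^{r-2}).
\]
By (C2), this function is the anticanonical Hilbert polynomial of the moduli space
of bundles on a smooth curve. Comparing coefficients, we see that $D$ is integral
and that $(K_X+D)\cdot D^{r-1}=0$.

We may regard $s_0$ as a rational section of $-K_N$. So
$\eta=s_0^{-1}\wedge\bigwedge d\log t_i$ is an invariant rational volume form on $X$.
Its logarithmic order along $v$ is $A_N(w)-w(s_0)$, because $v$ is monomial in the
$t_i$ and a uniformizer of $w$. Suppose that $v$ is given by an invariant prime
divisor on $X$. The coefficient of this divisor in $\dv\eta+D$ is then the integer
\[
A_N(w)+\ell(\kappa)-1.
\]
If $w$ is nontrivial, then $A_N(w)>0$. If $w$ is trivial, then $\ell$ is nonzero and
nonnegative on the cone of degrees, so $\ell(\kappa)>0$. Hence $\dv\eta+D$ is
effective. It has degree zero, so it vanishes, and $-K_X=D$.

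For arbitrary $v$ the logarithmic order of $\eta$ now also equals $A_X(v)-v(s_0)$.
This gives the formula for $A_X(v)$, which is positive as we have just seen. By
equivariant resolution, $X$ is klt. Finally, $S_X(v)=S(w)+\ell(\bar\kappa)$.
\end{proof}

\subsection{Symmetries and the barycenter}\label{s_symmetries}

Take a $\ZZ/2$-cycle in $\cG$, and for each $u$ choose $\alpha_u$ ramified exactly at
the half-edges of the cycle. By \eqref{flip}, tensoring with $(\alpha_u)$ induces an
automorphism of $X$, well defined modulo $\TT$. These automorphisms and $\TT$ generate
a group $\GG$, which is an extension of a finite group by $\TT$.

A non-separating edge lies on a cycle, so its coordinate in $\bar\kappa$ is $2$. If
$C$ has no separating node, then $\bar\kappa=\kappa$ and $\beta_X(v)=\beta(w)$. In this
case a $\GG$-invariant $v$ has nontrivial restriction $w$. Otherwise $\ell$ would be
invariant under the cycles, hence a multiple of $m$, and $v$ would be trivial.

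Now let an edge $e$ separate $C$ into sides of genera $g_1\le g_2$. Let $a_e$ be the
label of its half-edge on the first side, and $\bar a_e$ the corresponding coordinate
of $\bar\kappa$. Call a side \textbf{odd} if it contains an odd number of reversed
edges, counting $e$ with the second side.

\begin{lem}\label{barycenter}
If $d=1$ and $g_1=g_2$, then $\bar a_e=2$. In all other cases $\bar a_e>2$ if the
first side is odd, and $\bar a_e<2$ if it is even.
\end{lem}
\begin{proof}
By the Verlinde formula, an even side of genus $h$ contributes for an even label $a_e$
the factor
\[
\Bigl(\frac{k+2}2\Bigr)^{h-1}\sum_{j=1}^{k+1}
\sin\frac{\pi j(a_e+1)}{k+2}\Bigl(\sin\frac{\pi j}{k+2}\Bigr)^{1-2h}.
\]
As $k\to\infty$ with $x=a_e/k$, this becomes proportional to
$\phi_h(x)=\sum_{j\ge1}j^{1-2h}\sin\pi jx$. An odd side contributes $\phi_h(1-x)$.
The limit distribution of $x$ has density proportional to the product of the two
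contributions.

The function $\phi_{h+1}$ vanishes at $0$ and $1$, and $\phi_{h+1}''=-\pi^2\phi_h$. Up
to positive constants, $\phi_1=1-x$ and $\phi_2=x(1-x)(2-x)$. We claim that
$\phi_h/\phi_{h+1}$ decreases on $(0,1)$. This holds for $h=1$. If it holds for $h$,
then for any constant $t$ the function $\phi_{h+1}-t\phi_{h+2}$ is first concave and
then convex, and it vanishes at both ends. It therefore cannot pass from negative to
positive values, which proves the claim. The decrease is strict by analyticity.

Since $\phi_h\to\sin\pi x$, for $x<\frac12$ the ratios $r_h=\phi_h(x)/\phi_h(1-x)$
satisfy $r_1>r_2>\dots>1$. If the first side is odd, the density at $1-x$ divided by
the density at $x$ is $r_{g_1}r_{g_2}$ for $d=0$, and $r_{g_1}/r_{g_2}$ for $d=1$. If the
first side is even, we get the inverses.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}, part 2]
By Lemma~\ref{barycenter}, $\bar\kappa\ne\kappa$. By Proposition~\ref{fano}, some
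one-parameter subgroup of $\TT$ gives a valuation with $\beta_X<0$.
\end{proof}

\begin{ex}
There are two trivalent graphs of genus two. The even model of the theta graph is
$\PP^3$. For the dumbbell the density is proportional to $(1-x)^2$, so $\bar a_e=1$
and the even model is K-unstable.
\end{ex}

\subsection{Isolating a vertex}\label{s_isolate}

From here until the end of Section~\ref{s_stability}, the curve $C$ has no separating
node. Remove a vertex $u$ from the topological space $\cG$. The connected components
of the remainder divide $\Sigma_u$ into \textbf{classes}, each with at least two
elements. Put
\[
G_u=\{\alpha\in\Pic(\fB_u)[2]:\ \Ram(\alpha)\text{ meets each class in an even
number of points}\}.
\]
For $\alpha\in G_u$ the set $\Ram(\alpha)$ extends to a cycle. So $\GG$ acts on
$\CC(N_u)$ through the whole group $G_u$.

We define a stable curve $C^u$ by keeping the vertex $u$ and its loops, and replacing
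each other component of the remainder by a union of three-pointed lines with the
same arithmetic genus and the same legs. For the dual graph of this union we take a
trivalent tree, or a single edge if there are two legs, and insert a chain of bigons
into one edge. Then $C^u$ has no separating node.

Choose the reversed edges among the edges at $u$. Each nonzero piece of $R(C^u)$ is a
single space $V_u(\lambda)$. By factorization, $V_u(\lambda)$ occurs in $R(C)$ and in
$R(C^u)$ with the same total multiplicity. Hence for a valuation $w$ on $N_u$, the
number $S(w)$ is the same for both curves.

\section{Prym varieties at a vertex}\label{s_prym}

We fix a vertex $u$ and drop it from the notation of Section~\ref{s_parabolic}. Thus
in this section $N=N_u$ and $G=G_u$.

\begin{thm}\label{key}
Let $w$ be a $G$-invariant divisorial valuation on $N$ whose residue field is the
function field of a rationally connected variety. Then $\beta(w)>0$.
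\end{thm}

This is the combination of Propositions~\ref{contains} and~\ref{estimate} below. We
first describe the subvarieties which appear in them.

\subsection{Fixed loci}

Let $\alpha\in G$ have $2\rho>0$ ramification points. It defines a connected \'etale
double cover $\pi\colon\widetilde\fB\to\fB$ with involution $\iota$. The coarse curve
$\widetilde B$ has genus $2\gamma-1+\rho$. A bundle $E$ with an isomorphism
$\psi\colon E\to E\otimes\alpha$ such that $\psi^2=1$ is the same as a direct image
$\pi_*M$ of a line bundle. Changing the sign of $\psi$ replaces $M$ by $\iota^*M$. Put
\[
Q_\alpha=\{M\in\Pic\widetilde\fB:\ \det\pi_*M\simeq\cO(\tfrac12\Sigma)\}.
\]
Over an unramified marked point there are two orbifold points, and $M$ has nontrivial
character at exactly one of them. For each choice of these points we get a fiber of
the norm map of $\widetilde B\to B$. This fiber is connected, since the cover is
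ramified \cite{Mu}. So the components of $Q_\alpha$ are indexed by these choices,
and they are translates of the Prym variety, of dimension $\gamma-1+\rho$.

Put $\xi=M\otimes\iota^*M^{-1}$. The bundle $E=\pi_*M$ is semistable, and it is stable
if $\xi$ is nontrivial. This holds for the general $M$ in each component: either some
marked point is unramified, or the dimension is $\gamma-1+n/2>0$. We call the closure
in $N^s$ of the image of a component of $Q_\alpha$ a \textbf{Prym locus}. It is a
component of the fixed locus of $\alpha$.

We have $\operatorname{ad}E=\alpha\oplus\pi_*\xi$, and $\psi$ acts on the summands by $1$
and $-1$. So the normal space of the Prym locus is $H^1(\widetilde\fB,\xi)$. The direct
image of $\xi$ on $\widetilde B$ has degree $2\rho-n$, hence
\begin{equation}\label{codim}
-\chi(\widetilde\fB,\xi)=2\gamma+n-\rho-2 .
\end{equation}

\subsection{Centers of invariant valuations}

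\begin{prop}\label{contains}
For $w$ as in Theorem~\ref{key}, the center of $w$ on $N$ contains a Prym locus.
\end{prop}
\begin{proof}
Let $\rho$ be the number of classes, so $|G|=2^{2\gamma+n-\rho}$. Choose two points
$p_j,q_j$ in the $j$-th class, and choose $b\in G$ ramified exactly at these $2\rho$
points.

\emph{Step 1. A variety which is smooth along the fixed locus.}
We construct an elementary abelian $2$-group $G'$ mapping onto $G$ and a projective
$G'$-variety $\overline\cN$. It will have a smooth invariant open subset $\cN$
containing all fixed points of a lift of $b$, which we again call $b$.

Suppose first that some class has at least three points. We take $G'=G$,
$\overline\cN=N^{ss}$ and $\cN=N^s$. If $L\oplus L'$ were fixed by $b$, then
$L'\simeq L\otimes b$. This is impossible, as $L$ and $L'$ have different characters at
a marked point where $b$ is unramified.

Now suppose that all classes are pairs. Identify the fibers of $\cO(\frac12\Sigma)$ at
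$p_j$ and $q_j$. Consider semistable bundles $E$ with \emph{gluings}
$E_{p_j}\to E_{q_j}$ of determinant one, which preserve the signs of the eigenlines for
$j=1$ and exchange them for $j>1$. The gluings form a $(\CC^*)^\rho$-torsor over the
semistable stack, associated with line bundles $\cL_1,\dots,\cL_\rho$.

A glued bundle has only scalar automorphisms. Otherwise $E=L\oplus L'$ with $L$
preserved by all gluings. The number of marked points where $L$ has nontrivial
character is then $\rho-1$ modulo two, which contradicts $\deg L=\rho/2$. So the good
moduli space $\cN$ of the torsor is a smooth variety.

Let $\overline\cN$ be the relative $\Proj$ over $N^{ss}$ of the direct image of
\[
\bigoplus_{m\ge0}\ \bigoplus_{|i_1|,\dots,|i_\rho|\le m}
\cL_1^{i_1}\otimes\dots\otimes\cL_\rho^{i_\rho}.
\]
It contains $\cN$ as the nonvanishing locus of the degree one section $1$. At a point
outside $\cN$, the degrees of the nonvanishing homogeneous sections lie in one facet
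$i_j=\pm m$. Let $G'$ consist of the elements $\alpha\in G$ together with isomorphisms
$\alpha_{p_j}\simeq\alpha_{q_j}$ compatible with $\alpha^2\simeq\cO$. It has order
$2^\rho|G|$ and acts by tensor product. A lift of $b$ inverts all the $\cL_j$, so it
exchanges opposite facets. Hence its fixed points lie in $\cN$.

The torus-invariant divisorial extensions of $w$ to $\CC(\cN)$ form an affine space
over $\QQ$, and the finite group $G'$ fixes one of them. Its residue field is purely
transcendental over that of $w$.

In both cases we obtain a smooth projective rationally connected $G'$-variety $W$ with
an equivariant morphism $f\colon W\to\overline\cN$, whose image is the center of $w$ or
of its extension. The complex $\cF=Rf_*\cO_W$ is supported on $f(W)$, and
$R\Gamma(\cF)=\CC$ with the trivial action.

\emph{Step 2. The fixed locus $F$ of $b$.}
The choice of $\psi$ gives an \'etale double cover $\widetilde F\to F$. In the first
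case $\widetilde F=Q_b$. In the second case, compatibility with $\psi$ determines the
square of each gluing parameter, so $\widetilde F\to Q_b$ is a torsor under
$\ker(G'\to G)=\{\pm1\}^\rho$. Thus the components of $\widetilde F$ are abelian
varieties. The deck involution is free and has differential $-1$, so it preserves no
component. We may therefore identify each component of $F$ with a component of
$\widetilde F$. Let $\theta$ be the pullback to $F$ of the principal polarization of
the Jacobian of $\widetilde B$.

In K-theory, the normal bundle $\nu$ of $F$ is $-R\Gamma(\xi)$, plus a trivial bundle
of rank $\rho$ in the second case. By \eqref{codim}, its rank $c$ satisfies
\[
|G'|=2^{c+2}.
\]
The map $M\mapsto\xi$ is multiplication by two up to translation. The family $\xi$ is
numerically trivial over a fixed point of $\widetilde B$. So Grothendieck--Riemann--Roch
gives $\ch\nu=c+4\theta$. All power sums of degree at least two of the Chern roots
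$x_i$ vanish, and hence
\[
\ch\bigl(\textstyle\bigoplus_i\bigwedge^i\nu^*\bigr)=\prod_i(1+e^{-x_i})=2^ce^{-2\theta}.
\]
Let $\cE$ be the difference of the $+1$ and $-1$ eigenparts of $b$ on the derived
restriction of $\cF$ to $F$. The Lefschetz formula \cite{BFQ} for the trace of $b$ on
$R\Gamma(\cF)$ reads
\begin{equation}\label{lefschetz}
\int_F\ch(\cE)\,e^{2\theta}=2^c .
\end{equation}

\emph{Step 3. A linearized line bundle.}
Let $\Gamma\subset G'$ be the subgroup of elements unramified at $p_1$. It is a
complement of $\langle b\rangle$, of order $2^{c+1}$. We claim that its nonzero elements
have isolated fixed points on $F$, and that $2\theta$ is the class of a
$\Gamma$-linearized line bundle $\cL$.

We may assume $\dim F>0$. The stabilizer of a component $F_0$ acts on it with
differentials $\pm1$. Let $\Gamma_0$ be the subgroup with differential $+1$. An element
$\alpha\in\Gamma_0$ covers the translation by $\pi^*\alpha$ of a component of $Q_b$. As
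this component is preserved, $\Ram(\alpha)\subset\Ram(b)$. So $\Ram(\alpha)$ is a union
of pairs $\{p_j,q_j\}$. If $\pi^*\alpha$ is trivial, then $\alpha$ maps to zero in $G$,
and $\ker(G'\to G)$ acts freely on $\widetilde F$. Thus $\Gamma_0$ acts freely, which
proves the first claim.

Fix disjoint arcs from $p_j$ to $q_j$. The image in $G$ of an element
$\alpha\in\Gamma_0$ is Poincar\'e dual to a sum of closed curves and of some of these
arcs, and $\pi^*\alpha$ is dual to the preimage of this sum in $\widetilde B$. Any two
such preimages have even intersection number. Therefore the Riemann form of $2\theta$
is integral on the lattice of $F_0/\Gamma_0$. Choose a line bundle with this form on
$F_0/\Gamma_0$. If the stabilizer is larger than $\Gamma_0$, choose it symmetric for the
remaining involution and linearize it. Pulling it back to $F_0$ and transporting it
over the orbit of $F_0$ proves the second claim.

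\emph{Step 4. Parity.}
By \eqref{lefschetz}, the virtual representation $\chi(F,\cE\otimes\cL)$ of $\Gamma$ has
dimension $|\Gamma|/2$. The multiplicity of the trivial representation is an integer,
so some nonzero $b'\in\Gamma$ has nonzero trace. By the Lefschetz formula on $F$, there
is a fixed point $x$ of $b'$ with $\tr(b'\,|\,\cE_x)\ne0$. This number is the trace of
$\alpha=b+b'$ on the derived fiber of $\cF$ at $x$. Such a trace is locally constant on
the fixed locus $\cN^\alpha$, and it vanishes outside $f(W)$. Hence $f(W)$ contains a
connected component of $\cN^\alpha$.

The element $\alpha$ is ramified at $p_1$. The double cover of $\cN^\alpha$ given by the
choice of $\psi$ maps to $Q_\alpha$, and this map is open. In the first case it is an
open embedding. In the second case a ramified pair imposes an \'etale condition on its
gluing, as in Step 2. At an unramified pair, $\psi$ acts on the eigenlines by opposite
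signs, so compatibility is a locally constant condition. Therefore $f(W)$ has points
over $\pi_*M$ for the general $M$ in a component of $Q_\alpha$. These bundles are stable,
so they lie in the center of $w$ on $N$.
\end{proof}

\subsection{Vanishing along a Prym locus}

Let $P$ be a Prym locus, and let $c\ge1$ now denote its codimension in $N$. Take a
general point $x=[\pi_*M]$ of $P$, with normal space $\fn=H^1(\widetilde\fB,\xi)$. Choose
local coordinates $(y_1,\dots,y_c,z)$ at $x$ with $P=\{y=0\}$.

Let $s\ne0$ be a section of a line bundle, trivialized near $x$. Let $s_P(z,y)$ be its
part of lowest degree in $y$. Let $z^J$ be the first monomial in $z$ occurring in $s_P$,
for the graded lexicographic order. Its coefficient $f(y)$ is a homogeneous polynomial
on $\fn$, which we call the \textbf{leading form} of $s$. Let $y^I$ be the monomial of $f$
with least exponent $I_1$, then least $I_2$, and so on. We call $(J,I)$ the
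\textbf{exponent} of $s$. Exponents add under multiplication, and a space of sections
has as many exponents as its dimension.

\begin{lem}\label{lct}
If the center of a divisorial valuation $w$ contains $P$, then
$w(s)\le A_N(w)\max_iI_i$.
\end{lem}
\begin{proof}
Up to scalars, $y^I$ is a degeneration of $f$ under the diagonal torus, and $f$ is a
limit of forms $s_P(z,\cdot)$ for $z$ tending to $0$. Each nonzero $s_P(z,\cdot)$ is the
tangent cone of the restriction of $s$ to a normal slice. By semicontinuity and
inversion of adjunction, at some point of $P$ we have
$\lct(s)\ge\lct(y^I)=1/\max I_i$.
\end{proof}

\begin{lem}\label{hecke}
There is an irreducible subvariety $\Omega\subset\PP(\fn)$ which spans $\PP(\fn)$ and has
the following property. If the leading form of a section of level $k$ has degree
greater than $k/2$, then it vanishes on $\Omega$.
\end{lem}
\begin{proof}
Let $\{o,o'\}$ be a general fiber of $\pi$. The elementary modifications of
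$\pi_*(M(o))$ at $\pi(o)$ define a map $\PP^1\to\cM$, on which $(k,a)$ has degree $k$.
Two distinct points $0,\infty$ of this Hecke line correspond to $\pi_*M$ and
$\pi_*(M(o-o'))$. The two line bundles lie in the same component of $Q_\alpha$, so both
points map to the closure of $P$ in $\cM$.

The normal direction of the line at $0$ is the image of the coboundary map
$\xi(o)|_o\to H^1(\xi)$. It is dual to the evaluation of
$H^0(K_{\widetilde\fB}\otimes\xi^{-1})$ at $o$. Let $\Omega$ be the closure of the set of
these directions. It is irreducible and it spans.

Fix $o$ and let $M$ vary, which gives normal vectors $\omega(z)$ along $P$. Let $s$ have
order $h$ along $P$. If $s_P(z,\omega(z))\ne0$ for some $z$, then the restriction of $s$
to the corresponding line is nonzero and has order at least $h$ at both $0$ and
$\infty$. So $2h\le k$. Thus for $h>k/2$ the function $s_P(z,\omega(z))$ vanishes
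identically. Its coefficient of $z^J$ is $f(\omega(0))$.
\end{proof}

\begin{lem}\label{operators}
There is an integer $m_1$, independent of $\lambda$, with the following property. Let
$s\in V(\lambda)$ have leading form $f$, and let $p\in\Sym\fn$ be a homogeneous
differential operator with constant coefficients and $pf\neq0$. Then $pf$ is the leading
form of a section in $V(\lambda+m_1\kappa)$ with the same $J$.
\end{lem}
\begin{proof}
It is enough to find a map $D\colon V(\lambda)\to V(\lambda+m_1\kappa)$, given near $x$ by
a differential operator of order $\deg p$ whose symbol restricts to $p$ on the conormal
space $\fn^*$. Indeed, only the terms of $D$ with $\deg p$ derivatives in $y$ contribute
to the lowest degree in $y$. There the first monomial in $z$ is $z^J$, with
coefficient $pf$.

A conormal Higgs field pulls back to an off-diagonal matrix with entries $\varphi_0$ and
$\iota^*\varphi_0$. The trace of its square is $2\varphi_0\,\iota^*\varphi_0$. This is nonzero
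for $\varphi_0\ne0$, because $\widetilde B$ is irreducible. So the quadrics $q_\zeta$ have
no nontrivial common zero on $\fn^*$. Hence finitely many monomials generate $\Sym\fn$ as
a module over the polynomials in the $q_\zeta$.

Take $\sigma$ and $U$ as in Lemma~\ref{localize}, and extend $\sigma$ over a versal
deformation of $(B,\Sigma)$. Suppose that $D$ maps the bundle of the spaces $V(\lambda)$ to
that of the spaces $V(\lambda+m_0\kappa)$, is linear over the base, and is given on the
stable locus by a relative differential operator. Then $\nabla_\zeta D-D\nabla_\zeta$ has
the same properties. By (C1) its order is higher by two, and its symbol is the symbol of
$D$ multiplied by a fixed nonzero constant and by
\[
\Bigl(\frac1{k+4m_0+2}-\frac1{k+2}\Bigr)q_\zeta .
\]
Starting from multiplication by $\sigma$, we obtain operators
$V(\lambda)\to V(\lambda+m_0\kappa)$ whose symbol is $\sigma$ times any given product of
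the $q_\zeta$.

It remains to realize the finitely many monomials. Choose vector fields on $U$ equal to
$\partial/\partial y_i$ at $x$. Since $U$ is affine, they lift to derivations of
$R_B[1/\sigma]$ of degree zero. Since $R_B$ is finitely generated, after multiplication by
a power of $\sigma$ they preserve $R_B$. Their products realize the monomials, and shift
the degree by bounded multiples of $m_0\kappa$. We compose these with the operators
above, and make all shifts equal by multiplying by powers of $\sigma$.
\end{proof}

From now on the coordinate points of $\PP(\fn)$ are chosen on $\Omega$.

\begin{cor}\label{bounds}
Let $s\in V(\lambda)$ have level $k$ and exponent $(J,I)$. Put $h=k/2+2m_1$.
\begin{enumerate}
\item If $0\le I'\le I$ coordinatewise, then $(J,I')$ is an exponent of
$V(\lambda+m_1\kappa)$.
\item We have $I_1\le h$, and $I_1+I_i\le h$ for $2\le i\le c$.
\end{enumerate}
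\end{cor}
\begin{proof}
For the first part apply Lemma~\ref{operators} to $p=\partial^{I-I'}$.

By Lemmas~\ref{hecke} and~\ref{operators}, all derivatives of $f$ of degree greater than
$h$ vanish on $\Omega$. So $f$ has multiplicity at least $\deg f-h$ along $\Omega$. For
$c=1$ this means $I_1\le h$. For $c\ge2$ write $f=y_1^{I_1}f'$. Since $\Omega$ is
irreducible and not contained in $\{y_1=0\}$, the form $f'$ also has multiplicity at least
$\deg f-h$ along $\Omega$. At the $i$-th coordinate point, its monomial $y^I/y_1^{I_1}$ has
multiplicity $\deg f-I_1-I_i$. Hence $I_1+I_i\le h$.
\end{proof}

\begin{prop}\label{estimate}
If the center of a divisorial valuation $w$ on $N$ contains a Prym locus, then
$S(w)<A_N(w)$.
\end{prop}
\begin{proof}
We compute $S(w)$ in the ring $R(C^u)$. Let $\Delta$ be the closure of the set of points
$\frac1m(a,J,I)$, where $(J,I)$ is an exponent of the piece of degree $(m,a)$. This is a
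Newton--Okounkov body of $X_d(C^u)$. It is a convex body of full dimension $3g-3$, and the
points of degree $m$ equidistribute in it as $m\to\infty$ \cite{KK}. Let $\bar I_i$ be the
$I_i$-coordinate of its barycenter.

In each piece of degree $m$ choose a basis compatible both with $w$ and with the
filtration by exponents. Apply Lemma~\ref{lct} to the product of all the basis elements,
and let $m\to\infty$. We get
\[
S(w)\le A_N(w)\max_i\bar I_i .
\]
By Corollary~\ref{bounds}, applied to powers of sections, every chord of $\Delta$
parallel to the $I_i$-axis starts at $I_i=0$ and has length at most $2$. To conclude that
$\bar I_i<1$, we show that almost all of these chords are shorter than $2$.

For $c\ge2$ this follows from the inequalities $I_1+I_i\le2$, which hold on $\Delta$ for
all $i\ge2$.

For $c=1$ the closure of $P$ in $\cM$ is the divisor of a section in some $V(\mu)$.
Corollary~\ref{bounds} for its powers shows that $\mu$ has level at least $2$. At a point
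of $\Delta$ with $I_1=2$, the class $(4,a|_u)-2\mu$ lies in the cone $\{0\le a_p\le k\}$
and has level at most $0$. So it is zero. This determines $a|_u$, and such points lie in a
proper affine subspace.
\end{proof}

\section{Stability of the model}\label{s_stability}

\subsection{Valuations on a product}

\begin{lem}\label{product}
Let $N_1$ and $N_2$ be smooth projective varieties. Let $(V_i,V_i')$ be a finite family of
pairs of spaces of sections of line bundles, $V_i$ on $N_1$ and $V'_i$ on $N_2$. Suppose that
for some $\tau>0$ and all divisorial $w_2$ on $N_2$ we have
$\sum_i\dim V_i\cdot w_2(V_i')\le\tau A(w_2)$. Then for every divisorial $w$ on
$N_1\times N_2$, with restriction $w_1$ to $N_1$,
\[
\sum_iw(V_i\otimes V_i')\le\sum_i\dim V_i'\cdot w_1(V_i)+\tau\bigl(A(w)-A(w_1)\bigr).
\]
\end{lem}
\begin{proof}
Suppose that $w_1=t\ord_D$ with $t>0$, where $D$ is a smooth divisor on a smooth birational
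model $N_1'$ of $N_1$. Filter the sections on $N_1$ first by the order along $D$, and then by
the first monomial at a point of $D$. The graded pieces of $V_i$ are lines, so those of
$V_i\otimes V_i'$ are copies of $V_i'$.

Choose bases of the spaces $V_i\otimes V_i'$ compatible with this filtration and with $w$.
Let $s$ be the product of all their elements. Its order along $D\times N_2$ is
$h=\sum\dim V_i'\cdot\ord_D(V_i)$. Its leading coefficient is a product of bases of the
spaces $V_i'$, with $\dim V_i$ bases for each $i$. By assumption this product has log
canonical threshold at least $1/\tau$.

By semicontinuity, the same bound holds for the restriction of $Z=\dv s-h(D\times N_2)$ to
the fiber over a general point of $D$. By inversion of adjunction, the pair
$(N_1'\times N_2,\,D\times N_2+\tau^{-1}Z)$ is log canonical over the generic point of $D$.
Therefore
\[
w(s)-th\le\tau\bigl(A_{N_1'\times N_2}(w)-t\bigr)=\tau\bigl(A(w)-A(w_1)\bigr).
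\]
If $w_1$ is trivial, we omit $D$ and use the first monomial at a point of $N_1$.
\end{proof}

\subsection{From the vertices to the graph}

\begin{proof}[Proof of Theorem~\ref{A}, part 1]
Put $X=X_d(C)$ and $X^u=X_d(C^u)$. Again $N=\prod N_u$.

\emph{Step 1. Each $X^u$ is K-polystable.}
Let $v$ be a special valuation on $X^u$, invariant under the group $\GG$ of $C^u$. By
Sections~\ref{s_symmetries} and~\ref{s_isolate}, its restriction $w$ to $N_u$ is nontrivial
and $G_u$-invariant. The residue field of $w$ lies in that of $v$, so it is rationally
connected. By Theorem~\ref{key}, $\beta_{X^u}(v)=\beta(w)>0$. Now apply (K2).

\emph{Step 2. $X$ is K-semistable.}
Fix $\varepsilon>0$ and a large divisible $m$, and put $\tau=(1+\varepsilon)m\dim R_m$. A
divisorial valuation $w$ on $N_u$ extends to $X^u$ with $\ell=0$. By Step 1,
Proposition~\ref{fano} and (K4), we have
\[
\sum_aw(R_{m,a})\le\tau A(w),
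\]
and the left side is the same for $C^u$ and for $C$. By Lemma~\ref{product} and induction,
the inequality holds for valuations on any product of the $N_u$. Apply the lemma once more,
and let $m\to\infty$ and $\varepsilon\to0$. We obtain
\begin{equation}\label{chain}
\beta(w)\ge\beta(w')\ge0
\end{equation}
for every divisorial $w$ on $N$ and its restriction $w'$ to any product of factors. So $X$ is
K-semistable by (K1).

\emph{Step 3. Further automorphisms.}
The torus $\TT$ need not be maximal, so we enlarge $\GG$. Let $R'_u\subset R_{B_u}$ be the sum
of the spaces $V_u(\lambda)$ which occur in $R(C)$, or equivalently in $R(C^u)$. Let $H_u$ be
the identity component of its group of degree-preserving automorphisms. It acts on $X$ and on
$X^u$.

Modulo $\TT$, its image in $\Aut X^u$ is the identity component of the centralizer of $\TT$.
To see this, take a degree-preserving automorphism of $R(C^u)$ and two pieces equal to the
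same $V_u(\lambda)$. The actions on them differ by a rational function on $N_u$ which
multiplies $V_u(\lambda)$ into itself, hence by a constant. We remove these constants with the
grading torus, and then the automorphism descends to $R'_u$.

The kernel of $H_u\to\Aut X^u$ is diagonalizable. So $H_u$ is reductive by Step 1 and (K3).
The group $\GG$ normalizes $\prod H_u$, and together they generate a reductive subgroup of
$\Aut X$.

\emph{Step 4. $X$ is K-polystable.}
Let $v$ be a special valuation invariant under this subgroup, with restriction $w$ to $N$.
By (K2) and Step 2, it suffices to derive a contradiction from $\beta(w)=0$.

Order the vertices. Let $u$ be the first vertex such that the restriction $w'$ of $w$ to
$N'\times N_u$ is nontrivial, where $N'$ is the product of the earlier factors. By
\eqref{chain}, $\beta(w')=0$. After scaling, $w'$ is the order along a divisor which dominates
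$N'$. A component of its fiber over a very general $z\in N'$ defines a valuation $w_z$ on $N_u$
with $A(w_z)=A(w')$.

Let $V'$ be a space of sections on $N'$. Evaluation at $\dim V'$ very general points $z_i$
embeds $\{s\in V'\otimes V_u(\lambda):w'(s)\ge t\}$ into the direct sum of the spaces
$\{s\in V_u(\lambda):w_{z_i}(s)\ge t\}$. Hence $S(w_z)\ge S(w')$, and so $\beta(w_z)=0$.

By (K3), an invariant extension of $w_z$ to $X^u$ comes from a one-parameter subgroup. We may
take it to commute with $\TT$, so $w_z$ is induced by a one-parameter subgroup of $H_u$. The
valuation $w_z$ is $H_u$-invariant, because $w'$ is and $H_u$ is connected. So we may conjugate
the subgroup into a fixed maximal torus. Thus there are only countably many possibilities for
$w_z$, and one of them, say $w_0$, occurs for a Zariski dense set of very general points $z$.
Then $w'$ is the pullback of $w_0$.

So the restriction of $v$ to $\CC(N_u)$ is nontrivial and has $\beta=0$. It is $G_u$-invariant,
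with rationally connected residue field. This contradicts Theorem~\ref{key}.
\end{proof}

\section{Flat families}\label{s_families}

\subsection{Curves without separating nodes}

\begin{proof}[Proof of Theorem~\ref{B}, parts 1 and 2]
For any singular $C$, the variety $Y(C,\Lambda)$ degenerates to the normal variety $X_d(C)$,
so it is normal. In the family (C2) over a smooth versal base, the polarization is
anticanonical on the generic fiber. All fibers are integral and normal, so it is anticanonical
throughout, and the family is $\QQ$-Gorenstein. The same argument applies to the degenerations
in (C2). As $X_d(C)$ is klt, every $Y(C,\Lambda)$ is a Fano variety.

Part 1 now follows from Theorem~\ref{A} and (K5). In odd degree, the fibers over smooth curves
are K-stable by \cite{CR} for $g\ge3$ and by \cite{SS} for $g=2$. So the family (C2) defines
local morphisms to the K-moduli space on the locus of curves without separating nodes. They do
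not depend on $\Lambda$ over smooth curves, hence they glue and descend to the coarse space.
For smoothable Fano varieties, convergence in the K-moduli space is Gromov--Hausdorff
convergence \cite{LWX}.
\end{proof}

\subsection{One separating node}

\begin{proof}[Proof of Theorem~\ref{B}, part 3]
By (K5) it is enough to treat one degeneration of $(C,x_1,x_2)$. We take for $C$ a union of
three-pointed lines with exactly one separating node $e$, with sides of genera $g_1$ and $g_2$,
and with $x_i$ on the $i$-th side. We apply the degeneration (C2) at all nodes except $e$, and
trade each marked point for a reversed edge on its own side. The first side is then odd. Call
the result $X'$. It suffices to prove that $X'$ is K-semistable.

The variety $X'$ is defined like a phylogenetic model, except that the two lines through $e$
form a single vertex with four marked points. Number them so that $1$ and $2$ lie on the first
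side. At this vertex, $V(k,a)$ is a space of $\SL_2$-invariant polynomials of degrees
$a_1,\dots,a_4$ in four vectors. By factorization, it consists of those whose components
$\Sym^{a_e}\subset\Sym^{a_1}\otimes\Sym^{a_2}$ satisfy
\[
a_e\le2k-\max(a_1+a_2,\ a_3+a_4).
\]
The component $a_e$ is divisible exactly $(a_1+a_2-a_e)/2$ times by the determinant of the
first two vectors. So the condition is a pair of valuative inequalities, and the algebra is
normal.

Let $N=\PP^1$ be a GIT quotient of $(\PP^1)^4$ for general, almost equal weights. Let
$y_0,y_1,y_2\in N$ be the values of the cross ratio at which the first point meets the second,
third and fourth point. We have $V(\kappa)=H^0(N,-K_N)$, and $\kappa$ is interior to the cone of
degrees. So the proof of Proposition~\ref{fano} applies to $X'$. All remaining edges are
non-separating, so $\bar\kappa=\kappa$. By (K1) we have to show that $\beta(\ord_y)\ge0$ for
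all $y\in N$.

Each nonzero $V(k,a)$ is the space of all sections on $N$ which vanish to prescribed orders
$b_0,b_1,b_2\ge0$ at $y_0,y_1,y_2$. With signs depending on the choice of $N$,
\[
b_1=\max\bigl(0,\pm\tfrac12(a_1-a_2+a_3-a_4)\bigr),\qquad
b_2=\max\bigl(0,\pm\tfrac12(a_1-a_2-a_3+a_4)\bigr).
\]
Let $\bar b_i$ be the limit of the average of $b_i/m$. The dimensions of the graded pieces are
invariant under \eqref{flip} along a cycle through $1,2$, and along a cycle through $3,4$. Hence
$\bar b_1=\bar b_2$. The normalized average degree of the line bundles on $N$ is $2$. Therefore
\[
\beta(\ord_y)=\tfrac12(\bar b_0+\bar b_1+\bar b_2)-
\begin{cases}\bar b_i&\text{if }y=y_i,\\ 0&\text{otherwise.}\end{cases}
\]
This is nonnegative for $y\ne y_0$.

At $y_0$, the order of the component $a_e$ is $(k-a_e)/2$ plus a linear function of the degree.
This function vanishes at $\kappa$, because $V(\kappa)$ has no base points and its largest label
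is $a_e=4$. So $S(\ord_{y_0})=(4-\bar a_e)/2$. By Lemma~\ref{barycenter},
\[
\beta(\ord_{y_0})=\tfrac12(\bar a_e-2)\ge0.\qedhere
\]
\end{proof}

\begin{thebibliography}{ABHX}
\footnotesize
\bibitem[AZ]{AZ} H.~Abban, Z.~Zhuang, K-stability of Fano varieties via admissible flags, \emph{Forum Math. Pi} 10 (2022).
\bibitem[ABHX]{ABHX} J.~Alper, H.~Blum, D.~Halpern-Leistner, C.~Xu, Reductivity of the automorphism group of K-polystable Fano varieties, \emph{Invent. Math.} 222 (2020).
\bibitem[BFQ]{BFQ} P.~Baum, W.~Fulton, G.~Quart, Lefschetz--Riemann--Roch for singular varieties, \emph{Acta Math.} 143 (1979).
\bibitem[BF]{BF} P.~Belkale, N.~Fakhruddin, Triviality properties of principal bundles on singular curves, \emph{Algebr. Geom.} 6 (2019).
\bibitem[BG]{BG} P.~Belkale, A.~Gibney, On finite generation of the section ring of the determinant of cohomology line bundle, \emph{Trans. Amer. Math. Soc.} 371 (2019).
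\bibitem[BGM]{BGM} P.~Belmans, S.~Galkin, S.~Mukhopadhyay, Can one hear the shape of a lattice random walk?, arXiv:2610.08348.
\bibitem[BZF]{BZF} D.~Ben-Zvi, E.~Frenkel, Geometric realization of the Segal--Sugawara construction, in \emph{Topology, geometry and quantum field theory}, Cambridge Univ. Press, 2004.
\bibitem[BMW]{BMW} I.~Biswas, S.~Mukhopadhyay, R.~Wentworth, Geometrization of the TUY/Hitchin/KZ connection, \emph{Comm. Math. Phys.} 405 (2024).
\bibitem[BJ]{BJ} H.~Blum, M.~Jonsson, Thresholds, valuations, and K-stability, \emph{Adv. Math.} 365 (2020).
\bibitem[BLX]{BLX} H.~Blum, Y.~Liu, C.~Xu, Openness of K-semistability for Fano varieties, \emph{Duke Math. J.} 171 (2022).
\bibitem[BX]{BX} H.~Blum, C.~Xu, Uniqueness of K-polystable degenerations of Fano varieties, \emph{Ann. of Math.} 190 (2019).
\bibitem[Bu]{Bu} W.~Buczy\'nska, Phylogenetic toric varieties on graphs, \emph{J. Algebraic Combin.} 35 (2012).
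\bibitem[CR]{CR} I.~Cheltsov, J.~Ross, K-stability of moduli spaces of rank-two bundles over curves, arXiv:2612.49442.
\bibitem[DN]{DN} J.-M.~Drezet, M.~S.~Narasimhan, Groupe de Picard des vari\'et\'es de modules de fibr\'es semi-stables sur les courbes alg\'ebriques, \emph{Invent. Math.} 97 (1989).
\bibitem[JW]{JW} L.~Jeffrey, J.~Weitsman, Bohr--Sommerfeld orbits in the moduli space of flat connections and the Verlinde dimension formula, \emph{Comm. Math. Phys.} 150 (1992).
\bibitem[KK]{KK} K.~Kaveh, A.~Khovanskii, Newton--Okounkov bodies, semigroups of integral points, graded algebras and intersection theory, \emph{Ann. of Math.} 176 (2012).
\bibitem[Ke]{Ke} J.~Keller, \emph{The birational geometry of K-moduli spaces}, PhD thesis, University of California, San Diego, 2024.
\bibitem[La]{La} Y.~Laszlo, Hitchin's and WZW connections are the same, \emph{J. Differential Geom.} 49 (1998).
\bibitem[LS]{LS} Y.~Laszlo, C.~Sorger, The line bundles on the moduli of parabolic $G$-bundles over curves and their sections, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 30 (1997).
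\bibitem[LWX]{LWX} C.~Li, X.~Wang, C.~Xu, On the proper moduli spaces of smoothable K\"ahler--Einstein Fano varieties, \emph{Duke Math. J.} 168 (2019).
\bibitem[Ma]{Ma} C.~Manon, The algebra of conformal blocks, \emph{J. Eur. Math. Soc.} 20 (2018).
\bibitem[MY]{MY} H.-B.~Moon, S.-B.~Yoo, Finite generation of the algebra of type A conformal blocks via birational geometry II: higher genus, \emph{Proc. Lond. Math. Soc.} 120 (2020).
\bibitem[Mu]{Mu} D.~Mumford, Prym varieties I, in \emph{Contributions to analysis}, Academic Press, 1974.
\bibitem[SS]{SS} C.~Spotti, S.~Sun, Explicit Gromov--Hausdorff compactifications of moduli spaces of K\"ahler--Einstein Fano manifolds, \emph{Pure Appl. Math. Q.} 13 (2017).
\bibitem[SX]{SX} B.~Sturmfels, Z.~Xu, Sagbi bases of Cox--Nagata rings, \emph{J. Eur. Math. Soc.} 12 (2010).
\bibitem[Te]{Te} C.~Teleman, The quantization conjecture revisited, \emph{Ann. of Math.} 152 (2000).
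\bibitem[TUY]{TUY} A.~Tsuchiya, K.~Ueno, Y.~Yamada, Conformal field theory on universal family of stable curves with gauge symmetries, \emph{Adv. Stud. Pure Math.} 19 (1989).
\bibitem[Xu]{Xu} C.~Xu, \emph{K-stability of Fano varieties}, Cambridge Univ. Press, 2025.
\bibitem[XZ]{XZ} C.~Xu, Z.~Zhuang, Open problems in K-stability of Fano varieties, arXiv:2601.15576.
\bibitem[Zh]{Zh} Q.~Zhang, Rational connectedness of log $\QQ$-Fano varieties, \emph{J. Reine Angew. Math.} 590 (2006).
\bibitem[Z1]{Z1} Z.~Zhuang, Product theorem for K-stability, \emph{Adv. Math.} 371 (2020).
\bibitem[Z2]{Z2} Z.~Zhuang, Optimal destabilizing centers and equivariant K-stability, \emph{Invent. Math.} 226 (2021).
\end{thebibliography}

\end{document}
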